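\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\def\e{\varepsilon}
\def\a{\alpha}
\def\b{\beta}
\def\R{\mathbb R}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\C{\mathbb C}
\def\cD{\mathcal D}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\fH{\mathfrak H}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{que}{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\title{Real-analytic diffeomorphisms with arbitrary spectral multiplicities and disjointness of convolutions}
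\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For every $d\geq 2$ we realize every non-empty set $E\subset\N\cup\{\infty\}$ as the set of essential spectral multiplicities of a weakly mixing volume-preserving real-analytic diffeomorphism of $\T^d$. This solves the spectral multiplicity problem for ergodic probability-preserving transformations, together with its smooth version. The convolution powers of the maximal spectral type are pairwise singular, and we determine the multiplicities of all Cartesian powers. The proof applies the Approximation by Conjugation method to a chain of factors, each of which has its own group of symmetries.
\end{abstract}

\section{Introduction}

Let $T$ be an automorphism of a Lebesgue probability space $(X,\mu)$ and let $U_Tf=f\circ T$ be its Koopman operator. We write $\cM(T)$ for the set of essential values of the multiplicity function of $U_T$ on the space $L^2_0(X,\mu)$ of functions with zero mean. The \emph{spectral multiplicity problem} asks whether ergodicity places any restriction on this invariant.

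\begin{que}\label{q1}
Which sets $E\subset\N\cup\{\infty\}$ are equal to $\cM(T)$ for some ergodic $T$?
\end{que}

Many families of sets have been realized; see the surveys \cite{Da3,KanL}. Kwiatkowski and Lema\'nczyk \cite{KwL} obtained all sets containing $1$. Ageev \cite{Ag1} and Ryzhikov \cite{Ry1} showed that $\cM(T\times T)=\{2\}$ for a generic $T$. Finite sets containing $2$ were then treated by Katok and Lema\'nczyk \cite{KL}, and all sets containing $2$ by Danilenko \cite{Da2}. Ageev \cite{Ag2} solved Rokhlin's problem by realizing every singleton. Further examples are the sets $n\cdot E$ with $1\in E$ \cite{Da1} and the sets $\{p,q,pq\}$ \cite{Ry3}. Every subset of $\N$ occurs if the invariant measure is allowed to be infinite \cite{DR}. For probability spaces, $\{3,4\}$ and $\{3,5\}$ are singled out in \cite{Da2} as the simplest sets left out by the known constructions, and to our knowledge they have remained open.

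Danilenko \cite[section 10]{Da3} also raised the smooth form of the problem.

\begin{que}\label{q2}
Which sets $E$ are equal to $\cM(T)$ for an ergodic volume-preserving diffeomorphism $T$?
\end{que}

Blanchard and Lema\'nczyk \cite{BL} gave real-analytic examples on tori for sets that contain $1$ and are closed under least common multiples. On manifolds with a circle action, Kunde \cite{Ku} constructed $C^\infty$ diffeomorphisms $T$ with $\cM(T\times T)=\{2\}$, disjointness of convolutions and a good approximation of type $(h,h+1)$. Banerjee and Kunde \cite{BK2} obtained these three properties for real-analytic diffeomorphisms of $\T^d$, $d\geq2$. A recent preprint \cite{OA} constructs a $C^\infty$ diffeomorphism of $\T^3$ with simple Lebesgue spectrum, whose iterates realize every finite singleton in the $C^\infty$ category.

We answer both questions: there is no restriction, even for real-analytic maps of $\T^2$. Below, $\Diff^\omega_\infty(\T^d,\mu)$ is the group of volume-preserving diffeomorphisms homotopic to the identity whose lifts, and those of their inverses, extend to entire maps of $\C^d$.

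\begin{theorem}\label{main}
Let $d\geq2$ and let $E\subset\N\cup\{\infty\}$ be non-empty. There is a weakly mixing $T\in\Diff^\omega_\infty(\T^d,\mu)$ with the following properties.
\begin{enumerate}
\item $\cM(T)=E$.
\item The convolution powers $\sigma,\sigma*\sigma,\dots$ of the maximal spectral type $\sigma$ of $U_T$ on $L^2_0$ are pairwise singular.
\item For every $N\geq1$, the Cartesian power $T^{\times N}$ satisfies
\[
\cM(T^{\times N})=\Big\{\frac{N!}{(N-r)!}\,m_1\cdots m_r\ :\ 1\leq r\leq N,\ m_1,\dots,m_r\in E\Big\}.
\]
\item If $E=\{1\}$, then $T$ admits a good linked approximation of type $(h,h+1)$.
\end{enumerate}
\end{theorem}

The main theorem of \cite{BK2} is the case $E=\{1\}$, $N=2$. The bound $d\geq 2$ is optimal, because volume-preserving diffeomorphisms of the circle are isometries. The same proof gives a smooth result on other manifolds.

\begin{theorem}\label{smooth}
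Let $M$ be a compact connected manifold of dimension $d\geq2$ with a non-trivial smooth circle action preserving a smooth probability volume $\mu$. For every non-empty $E\subset\N\cup\{\infty\}$ there is a weakly mixing $T\in\Diff^\infty(M,\mu)$ with properties 1--4.
\end{theorem}

In both theorems $T$ can be chosen arbitrarily close to any element of the circle action. Unlike \cite{Ku}, we do not prescribe a Liouville rotation number. Our examples are not mixing.

We use the Approximation by Conjugation (AbC) method of Anosov and Katok \cite{AK}. Bounding multiplicities from below by an auxiliary action of a metabelian group is Ageev's idea \cite{Ag2}, developed further in \cite{Da1,Ry3}. The passage to real-analytic maps rests on the block-slide maps of \cite{BK1}. The new point is that different multiplicities can be placed on successive extensions without influencing each other. The symmetry of one factor is broken in the next extension, and this prevents the multiplicity of the factor from being inherited.

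\subsection*{Outline of the paper}
Section \ref{s:prel} contains the facts we need about finite group actions and about approximation by diffeomorphisms. Section \ref{s:spec} deals with periodic approximation and spectral theory. In section \ref{s:crit} we set up a measure-theoretic model, reduce the theorems to a criterion, and sketch the construction. The conjugation maps are built in sections \ref{s:constr} and \ref{s:hh}. The induction is carried out in section \ref{s:proof}.

\section{Preliminaries}\label{s:prel}

We write $\T=\R/\Z$ and $\chi(t)=\exp(2\pi it)$. Measure spaces are Lebesgue probability spaces, and null sets are ignored.

\subsection{Topologies}
The group $\Aut(X,\mu)$ carries the weak topology, that is, the strong operator topology on Koopman operators. It is a Polish group, and we fix a complete metric $d_w$ on it. For automorphisms of a compact manifold, convergence in measure implies weak convergence.

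We treat two settings at once.

In the \emph{analytic setting}, $M=\T^d$, $\cD=\Diff^\omega_\infty(\T^d,\mu)$ and $\phi^t(x)=(x_1+t,x_2,\dots,x_d)$. The group $\cD$ has the topology of uniform convergence of lifts and inverse lifts, modulo $\Z^d$, on each strip $\{z\in\C^d:\max_i|\operatorname{Im}z_i|<\rho\}$.

In the \emph{smooth setting}, $M$ is as in Theorem \ref{smooth} and $\cD=\Diff^\infty(M,\mu)$ with the $C^\infty$ topology. After dividing by its kernel we may assume that the circle action $\phi$ is effective. By \cite[Proposition 1]{FSW}, an invariant open subset of full measure in $M$ is then diffeomorphic to $\T\times(0,1)^{d-1}$, in such a way that $\mu$ becomes Lebesgue measure and $\phi^t$ becomes translation of the first coordinate. Diffeomorphisms with compact support in this subset extend to $M$ by the identity.

In both settings the topology of $\cD$ is given by a complete metric $d_\cD$. For each $H\in\cD$ the map $t\mapsto H^{-1}\phi^tH$ is $d_\cD$-continuous. In the analytic setting this follows from periodicity and the uniform continuity of entire maps on compact sets.

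\subsection{Free actions of finite groups}

\begin{lemma}\label{l:iso}
Let a finite group $G$ act freely on non-atomic spaces $Y$ and $Y'$, preserving the measures. Let $\omega:Y\to\Omega$ and $\omega':Y'\to\Omega$ be equivariant maps into a finite $G$-set which have the same distribution. Then there is an equivariant isomorphism $\theta:Y\to Y'$ with $\omega'\circ\theta=\omega$.
\end{lemma}

\begin{proof}
Pick a point $o$ in each orbit of $\Omega$. Its stabilizer acts freely on $\omega^{-1}(o)$ and on $\omega'^{-1}(o)$, with fundamental domains of equal measure. Choose a measure-preserving bijection between these domains and extend it equivariantly.
\end{proof}

\begin{lemma}\label{l:coord}
Let a finite group $G$ act freely on a non-atomic space $Y$, preserving the measure, and let $\cP$ be a finite partition of $Y$.
\begin{enumerate}
\item There is an equivariant isomorphism of $Y$ with $Y\times\T\times[0,1]$, where $G$ acts on the first factor, under which the atoms of $\cP$ depend only on the first coordinate.
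\item Let $A\leq G$ be abelian. There is a measure-preserving action $\gamma$ of a torus $\T^r$ on $Y$, commuting with $G$, such that all the spaces
\[
W_l=\{w\in L^2(Y): w\circ\gamma^u=\chi(l\cdot u)\,w\text{ for all }u\in\T^r\},\qquad l\in\Z^r,
\]
have dimension $[G:A]$, and every $\cP$-measurable function with zero mean is orthogonal to $W_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
After refining $\cP$ we may assume that $G$ permutes its atoms. Let $\Omega$ be the set of atoms and $\omega:Y\to\Omega$ the natural map. The distribution $\nu$ of $\omega$ is $G$-invariant. Part 1 is immediate from Lemma \ref{l:iso}.

For part 2, embed $A$ in $\T^r$ with $r\geq1$. Let $Y'$ be the quotient of $G\times\T^r$ by the relation $(ga,u)\sim(g,u+a)$, $a\in A$. The group $G$ acts on the left, $\T^r$ acts by translation, and the two actions commute. The space $Y'$ consists of $[G:A]$ free $\T^r$-orbits, which gives the dimension of $W_l$.

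Let $D$ be a fundamental domain for $A$ in $\T^r$. Each point of $Y'$ has a unique representative $(g,u)$ with $u\in D$, so $G$ acts freely. Choose $\omega_0:D\to\Omega$ with normalized distribution $\nu$, and put $\omega'(g,u)=g\,\omega_0(u)$ for $u\in D$. Then $\omega'$ is equivariant. It has normalized distribution $\nu$ on each set $\{g\}\times D$, and hence on each $\T^r$-orbit. So a function of $\omega'$ with zero mean has zero mean on each orbit. Now transport the torus action to $Y$ by Lemma \ref{l:iso}.
\end{proof}

\subsection{Approximation by diffeomorphisms}

The next statement is essentially known. Its smooth case goes back to \cite{AK}, and the combinatorial part of its analytic case is \cite[Theorem E]{BK1} for $d=2$. We include a proof for all dimensions.

\begin{proposition}\label{p:dense}
In both settings, and for every $q\in\N$, each $g\in\Aut(M,\mu)$ commuting with $\phi^{1/q}$ is a weak limit of elements of $\cD$ commuting with $\phi^{1/q}$.
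\end{proposition}

\begin{proof}
Let $\overline\cD_q$ be the weak closure of the centralizer of $\phi^{1/q}$ in $\cD$. It is a group. For a multiple $N\geq2q$ of $q$, cut $M$ into cubes of side $1/N$. Let $\Pi_N$ be the group of maps that permute these cubes by translations and commute with $\phi^{1/q}$. Let $\Pi_N^0$ be the subgroup preserving the sector $\Delta=\{0\leq x_1<1/q\}$. It is the symmetric group of the cubes in $\Delta$.

\emph{Step 1: $\Pi^0_N\subset\overline\cD_q$.} In the analytic setting, consider a shear $x_i\mapsto x_i+s(x)$, where $s$ is independent of $x_i$ and $1/q$-periodic in $x_1$. If $s$ is a real trigonometric polynomial, the shear lies in $\cD$ and commutes with $\phi^{1/q}$. By approximation in $L^2$, it lies in $\overline\cD_q$ whenever $s$ is a step function.

Fix a cube $Q$ and $i\geq2$. Let $R$ slide the line of cubes through $Q$ in the $x_1$-direction by $\pm1/N$. Let $R'$ slide the $q$ lines through the cubes $\phi^{l/q}Q$ in the $x_i$-direction by $\pm1/N$. Both are shears of the above kind, and their supports meet exactly in the cubes $\phi^{l/q}Q$. Hence $R'RR'^{-1}R^{-1}$ consists of a $3$-cycle on $\{Q,RQ,R'Q\}$ and its translates under $\phi^{1/q}$. Any two adjacent cubes of $\Delta$ belong to such a triple contained in $\Delta$. A connected family of $3$-cycles generates the alternating group, so $\overline\cD_q$ contains the even elements of $\Pi_N^0$. Finally, every element of $\Pi_N^0$ is an even element of $\Pi^0_{2N}$.

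In the smooth setting it suffices to approximate a transposition of two adjacent cubes by diffeomorphisms supported in the interior of their union, and to repeat these in the other sectors. Such a transposition is a product of three half-turns in a coordinate plane: one of the union and one of each cube. Rescale the box in question to $[-1,1]^d$, with the half-turn acting on $(x_1,x_2)$. The planar Hamiltonian $K=(x_1^{2m}+x_2^{2m})^{1/m}$ is even and homogeneous of degree two. So its orbits have a common period, and its flow at half this period is the half-turn. Replace $K$ by $\eta(K)\zeta(x_3,\dots,x_d)$. Here $\eta$ is constant near $0$, vanishes on a neighbourhood of $[1,\infty)$, and has derivative $1$ on most of $[0,1]$; the cutoff $\zeta$ has compact support and equals $1$ on most of $(-1,1)^{d-2}$. For large $m$ the resulting diffeomorphism agrees with the half-turn outside a set of small measure.

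\emph{Step 2: $\Pi_N\subset\overline\cD_q$.} In both settings the slide $R$ of one $x_1$-line by $1/N$ is a limit of shears, so it lies in $\overline\cD_q$. Let $R_0\in\Pi^0_N$ be the cyclic shift of the cubes of this line within each sector. Then $R_0^{-1}R$ acts as $\phi^{1/q}$ on one $\phi^{1/q}$-orbit of cubes and fixes all other cubes. Together with $\Pi_N^0$, this map generates the wreath product $\Pi_N$.

\emph{Step 3: density.} Let $Q_1,\dots,Q_s$ be the cubes of side $1/N$ in $\Delta$. The sets $\phi^{l/q}gQ_i$ form a partition of $M$. Take a large multiple $N'$ of $N$. For each cube $Q'\subset\Delta$ of side $1/N'$, choose $(i,l)$ maximizing $\mu(Q'\cap\phi^{l/q}gQ_i)$ and put $\phi^{-l/q}Q'$ into a set $B_i$. Then the sets $\phi^{l/q}B_i$ form a partition, and $\mu(B_i\triangle gQ_i)\to0$ as $N'\to\infty$. By moving a vanishing proportion of the small cubes between the sets $B_i$ we can also achieve $\mu(B_i)=\mu(Q_i)$. Some element of $\Pi_{N'}$ then maps each $Q_i$ onto $B_i$. Since $N$ is arbitrarily large, $g\in\overline\cD_q$.
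\end{proof}

\section{Periodic approximation and spectral theory}\label{s:spec}

\subsection{Approximation of type $(h,h+1)$}
We use the terminology of \cite{Ka,BK2}. A \emph{tower} is a finite sequence of disjoint sets of equal measure, called its levels. We write $\tau$ for the cyclic permutation of the levels of a tower.

\begin{definition}
An automorphism $T$ admits a \emph{good linked approximation of type $(h,h+1)$} if there is a sequence of pairs of disjoint towers $(c_{i,0})_{0\leq i<m}$, $(c_{i,1})_{0\leq i\leq m}$, with $m\to\infty$, such that:
\begin{itemize}
\item the measures of both towers stay bounded away from zero;
\item $\sum_c\mu(Tc\,\triangle\,\tau c)=o(1/m)$, where $c$ runs over all levels;
\item every measurable set is approximated, with error tending to zero, by unions of the sets $c_{i,0}\cup c_{i,1}$, $0\leq i<m$.
\end{itemize}
\end{definition}

\subsection{Bounds on spectral multiplicities}
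Let $U$ be a unitary operator on a separable Hilbert space $\cH$. We denote by $Z_U(w_1,\dots,w_e)$ the closed span of the vectors $U^nw_i$, $n\in\Z$. The following upper bound is classical; compare \cite{KS,Ka}.

\begin{lemma}\label{l:upper}
Let $e\in\N$. Suppose that for every finite $\cF\subset\cH$ and $\e>0$ there are $w_1,\dots,w_e\in\cH$ with $\dist(f,Z_U(w_1,\dots,w_e))<\e$ for all $f\in\cF$. Then all essential multiplicities of $U$ are at most $e$.
\end{lemma}

\begin{proof}
Otherwise $U$ has a reducing subspace on which it is multiplication by $z$ in $L^2(\mathbb S^1,\nu;\C^{e+1})$, for some probability measure $\nu$. Let $f_0,\dots,f_e$ be the constant functions given by the standard basis. Given $w_1,\dots,w_e$, let $W(z)\subset\C^{e+1}$ be spanned by the values at $z$ of their projections to this subspace. The projection of any element of $Z_U(w_1,\dots,w_e)$ takes its value in $W(z)$ for almost every $z$. Therefore
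\[
\sum_{i=0}^e\dist\big(f_i,Z_U(w_1,\dots,w_e)\big)^2\geq\int\big(e+1-\dim W(z)\big)\,d\nu(z)\geq1,
\]
which contradicts the hypothesis.
\end{proof}

\begin{lemma}\label{l:lower}
Let $F$ be a countable field and $C\leq F^*$ a subgroup of finite order $m$. Suppose that $U$ commutes with a unitary representation $\pi$ of the affine group $F\rtimes C$ which has no non-zero $F$-invariant vector. Then all essential multiplicities of $U$ are at least $m$.
\end{lemma}

\begin{proof}
Let $P$ be the projection-valued measure of $\pi|_F$ on the dual $\widehat F$ of the additive group. It commutes with $U$ and vanishes on the trivial character. If a character is fixed by some $c\neq1$ in $C$, then it is trivial on $(c-1)F=F$. So $C$ acts freely on $\widehat F\setminus\{1\}$, and this action has a Borel fundamental domain $D$. Thus $\cH=\bigoplus_{c\in C}P(cD)\cH$. The summands reduce $U$ and are permuted transitively by $\pi(C)$. Hence $U$ is a sum of $m$ unitarily equivalent operators.
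\end{proof}

\subsection{Disjointness of convolutions}
The use of weak limits in the next lemma follows \cite{St,Ag1,Ry2}.

\begin{lemma}\label{l:conv}
Let $T$ be ergodic, with $\cM(T)=E$. Suppose that for every rational $a\in(0,1)$ the operator $aI+(1-a)U_T$ is a weak limit of powers of $U_T$. Then $T$ is weakly mixing and has properties 2 and 3 of Theorem \ref{main}.
\end{lemma}

\begin{proof}
An eigenvalue $z$ satisfies $|a+(1-a)z|=1$, so $z=1$. Hence $T$ is weakly mixing, and $\sigma$ is a continuous measure, which we normalize. Equip $\Omega=\bigsqcup_{r\geq1}(\mathbb S^1)^r$ with the measure $\sum_r2^{-r}\sigma^{\otimes r}$. For $\mathbf z=(z_1,\dots,z_r)$ put
\[
p(\mathbf z)=z_1\cdots z_r,\qquad P_{\mathbf z}(a)=\prod_{i=1}^r\big(a+(1-a)z_i\big).
\]
If $U_T^{n_k}\to aI+(1-a)U_T$ weakly, then $p(\mathbf z)^{n_k}\to P_{\mathbf z}(a)$ weakly in $L^2(\Omega)$. The functions of $p$ form a closed subspace of $L^2(\Omega)$. So there is a Borel set $\Omega_0$ of full measure on which $p(\mathbf z)$ determines $P_{\mathbf z}(a)$ for all rational $a\in(0,1)$. We may assume that $\Omega_0$ is invariant under permutations of coordinates, and that the coordinates of its points are distinct and different from $1$.

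The polynomial $P_{\mathbf z}$ then has degree $r$ and roots $z_i/(z_i-1)$. Thus on $\Omega_0$ the value $p(\mathbf z)$ determines both $r$ and the set $\{z_1,\dots,z_r\}$. It follows that the measures $\sigma^{*r}=p_*\sigma^{\otimes r}$ are pairwise singular, and that $p$ is $r!$-to-one on $\Omega_0\cap(\mathbb S^1)^r$. If $m(\cdot)$ is the multiplicity function of $U_T$ on $L^2_0$, then $U_T^{\otimes r}$ on $(L^2_0)^{\otimes r}$ has multiplicity $r!\,m(z_1)\cdots m(z_r)$ at $p(\mathbf z)$. Property 3 follows because $L^2_0(X^N)$ is the sum of $\binom Nr$ copies of $(L_0^2)^{\otimes r}$ over $1\leq r\leq N$.
\end{proof}

\section{Criterion for the proof of the theorems}\label{s:crit}

\subsection{The model}
Enumerate $E=\{e_j:j\in J\}$ without repetitions, where $J=\{1,\dots,|E|\}$ or $J=\N$. To each $j$ we attach a countable group $\Lambda_j$, which is an increasing union of finite groups $\Lambda_{j,k}$, and abelian subgroups $F_{j,k}\leq\Lambda_{j,k}$.

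If $e_j=1$, all these groups are trivial. If $e_j>1$, choose a prime $\ell$ that does not divide $e_j$, or any prime if $e_j=\infty$. Let $F_j$ be the algebraic closure of $\mathbb F_\ell$ and $F_{j,k}$ its subfield with $\ell^{k!}$ elements. Let $C_j\leq F_j^*$ be the subgroup of order $e_j$, with $C_j=F_j^*$ if $e_j=\infty$. Put
\[
\Lambda_j=F_j\rtimes C_j,\qquad\Lambda_{j,k}=F_{j,k}\rtimes(C_j\cap F_{j,k}).
\]
In all cases
\begin{equation}\label{e:index}
[\Lambda_{j,k}:F_{j,k}]\leq e_j.
\end{equation}
The group $\Lambda_j$ acts freely on $Y_j=[0,1]^{\Lambda_j}$ by the Bernoulli shift. When $e_j>1$, the infinite subgroup $F_j$ acts ergodically. We set
\[
X=\T\times\prod_{j\in J}Y_j,\qquad\phi^t(x,y_1,y_2,\dots)=(x+t,y_1,y_2,\dots),
\]
and let $\Lambda_j$ act on the coordinate $y_j$. A measure isomorphism of $\prod_jY_j$ with $(0,1)^{d-1}$ identifies $(X,\phi)$ with $(M,\phi)$. We fix such an identification and denote the measure by $\mu$.

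Let $\cL_0$ be the constants, and for $j\in J$ put
\[
\cL_j=L^2(\T\times Y_1\times\dots\times Y_j),\qquad\cH_j=\cL_j\ominus\cL_{j-1}.
\]
Then $L_0^2(X)=\bigoplus_j\cH_j$. The formula $\pi_j(\lambda)f=f\circ\lambda^{-1}$ defines a representation of $\Lambda_j$ on $\cH_j$. Define the groups
\begin{align*}
\cG&=\{g\in\Aut(X,\mu):U_g\cL_j=\cL_j\text{ for all }j\},\\
\cG(q,k)&=\{g\in\cG:g\phi^{1/q}=\phi^{1/q}g,\text{ and }U_g|_{\cH_j}\text{ commutes with }\pi_j(\Lambda_{j,k})\text{ for all }j\}.
\end{align*}
The group $\cG$ is closed, and every $\phi^t$ belongs to every $\cG(q,k)$. We stress that $U_g$ need not commute with $\Lambda_{j,k}$ on $\cH_i$ for $i>j$.

\begin{lemma}\label{l:adm}
Let $g$ be an automorphism of $\T\times Y_1\times\dots\times Y_j$ which commutes with $\phi^{1/q}$ and with $\Lambda_{j,k}$, and such that $U_g$ is the identity on $\cL_{j-1}$. Extended by the identity in the remaining coordinates, $g$ belongs to $\cG(q,k)$.
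\end{lemma}

\begin{proof}
For $i<j$, the operator $U_g$ is the identity on $\cL_i$. For $i\geq j$, it preserves $\cL_i$, and the map $g$ commutes with $\Lambda_{i,k}$.
\end{proof}

\subsection{Statement of the criterion}
We introduce three kinds of subsets of $\cG$. Throughout, $\e>0$ and $\cF,\cF'$ are finite sets.

\begin{itemize}
\item For $\cF\subset\cH_j$ and $\cF'\subset\cL_{j-1}$, the set $\cO_1(j,\cF,\cF',\e)$ consists of all $S\in\cG$ with the following two properties.
\begin{enumerate}
\item[(a)] If $e_j<\infty$, there are $w_1,\dots,w_{e_j}\in\cH_j$ with $\dist(f,Z_{U_S}(w_1,\dots,w_{e_j}))<\e$ for all $f\in\cF$.
\item[(b)] There is a Laurent polynomial $P$ with $\|P(U_S)f-f\|<\e$ and $\|P(U_S)f'\|<\e$ for all $f\in\cF$, $f'\in\cF'$.
\end{enumerate}
\item For $\cF\subset L^2(X)$ and $a\in(0,1)$, the set $\cO_2(a,\cF,\e)$ consists of all $S\in\cG$ such that, for some $n\geq1$,
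\[
\big|\big\langle(U_S^n-aI-(1-a)U_S)f,f'\big\rangle\big|<\e\qquad\text{for all }f,f'\in\cF.
\]
\item The third kind is used only when $E=\{1\}$. For a finite partition $\mathcal A$ of $X$, the set $\cO_3(\mathcal A,\e)$ consists of all $S\in\cG$ for which there are $m>1/\e$ and disjoint towers $(c_{i,0})_{0\leq i<m}$, $(c_{i,1})_{0\leq i\leq m}$ as follows. Each tower has measure greater than $1/3$, we have $\sum_c\mu(Sc\,\triangle\,\tau c)<\e/m$, and each union of atoms of $\mathcal A$ differs by measure less than $\e$ from a union of sets $c_{i,0}\cup c_{i,1}$.
\end{itemize}

We call all of these \emph{test sets}. They are open in $\cG$: once the vectors, polynomials, exponents or towers are fixed, each is given by finitely many strict inequalities between continuous functions of $S$. If $\cO$ is a test set and $g\in\cG$, then $g\cO g^{-1}$ is a test set, obtained by replacing each $f$ by $f\circ g^{-1}$ and $\mathcal A$ by $g\mathcal A$.

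Fix a dense sequence in each of the spaces $\cH_j$, $\cL_j$ and $L^2(X)$, and denote the one in $\cH_j$ by $(f_{j,i})_{i\geq1}$. Fix also an increasing generating sequence of finite partitions. Let $\cO^{(1)},\cO^{(2)},\dots$ enumerate the test sets formed from these data with rational $a$ and $\e$.

\begin{proposition}\label{p:crit}
Let $S\in\bigcap_n\cO^{(n)}$. Suppose that for every $j$ with $e_j>1$ the operator $U_S|_{\cH_j}$ commutes with a unitary representation of $\Lambda_j$ that has no non-zero $F_j$-invariant vector. Then $S$ is weakly mixing and has properties 1--4 of Theorem \ref{main}.
\end{proposition}

\begin{proof}
By (a) and Lemma \ref{l:upper}, the multiplicity on $\cH_j$ is at most $e_j$. If $e_j>1$, apply Lemma \ref{l:lower} to the finite subgroups of $C_j$. It shows that the multiplicity on $\cH_j$ is at least $e_j$, also when $e_j=\infty$. So $U_S|_{\cH_j}$ has homogeneous spectrum of multiplicity $e_j$.

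Let $f\in\cH_j$ and $f'\in\cL_{j-1}$ belong to the chosen dense sequences, and let $\sigma_f,\sigma_{f'}$ be their spectral measures. By (b) there are Laurent polynomials converging to $1$ in $L^2(\sigma_f)$ and to $0$ in $L^2(\sigma_{f'})$. A subsequence converges almost everywhere for both measures, so $\sigma_f\perp\sigma_{f'}$. Hence the maximal spectral types on $\cH_j$ and $\cL_{j-1}$ are singular. Since $\cL_{j-1}$ contains the constants, no $\cH_j$ contains a non-zero invariant vector, and $S$ is ergodic. Moreover the types on the spaces $\cH_j$ are pairwise singular, so $\cM(S)=E$.

The sets $\cO_2$ give the hypothesis of Lemma \ref{l:conv}, and the sets $\cO_3$ give property 4.
\end{proof}

\subsection{Sketch of the construction}
We obtain $S$ as a limit of conjugates $\fH_n^{-1}\phi^{\a_{n+1}}\fH_n$, where $\a_n=p_n/q_n$, $\fH_n=\mathfrak h_n\fH_{n-1}$ and $\mathfrak h_n\in\cG(q_n,k_n)$. As $k_n\to\infty$, each element of $\Lambda_j$ eventually commutes with all further conjugation maps on $\cH_j$. It therefore survives as a symmetry of the limit. What has to be shown is that every test set can be reached without destroying the finitely many symmetries already in place.

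\begin{definition}
An open set $\cO\subset\cG$ is \emph{accessible} if, for every $\a=p/q$ in lowest terms and every $k\in\N$, there is $h\in\cG(q,k)$ such that $\a$ lies in the closure of $\{\b:h^{-1}\phi^\b h\in\cO\}$.
\end{definition}

The main case is $\cO_1$. There we cut $Y_1\times\dots\times Y_{j-1}$ into small cells, and over each cell we let the circle wind through the fibre $Y_j$ with a different speed. Functions in $\cH_j$ living over different cells then have different frequencies, whatever symmetries the base has. The only multiplicity left is the index in \eqref{e:index}. A related separation of frequencies by large integer speeds appears in \cite{OA}.

Finally, Proposition \ref{p:dense} lets us follow the construction by a sequence of diffeomorphisms whose limit is isomorphic to $S$. Comparisons of this kind go back to \cite{AK}; see also \cite{FW}. The diffeomorphisms themselves need not respect any of the factors or symmetries.

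\section{Explicit constructions}\label{s:constr}

In this section $\a=p/q$ and $k$ are fixed.

\subsection{Separation of frequencies}

\begin{proposition}\label{p:O1}
Every set $\cO_1(j,\cF,\cF',\e)$ is accessible.
\end{proposition}

\begin{proof}
Write $Y'=Y_1\times\dots\times Y_{j-1}$, which is a point if $j=1$, and use coordinates $(x,y',y)\in\T\times Y'\times Y_j$. Put $\delta=\e/6$. Choose $K\in\N$, a partition $\{B_1,\dots,B_s\}$ of $Y'$ and a finite partition $\cP$ of $Y_j$ such that every $f\in\cF\cup\cF'$ is at distance less than $\delta$ from its orthogonal projection $\bar f$ to the span of the functions
\[
\chi(mx)\,1_{B_b}(y')\,w(y),\qquad|m|\leq K,\quad1\leq b\leq s,\quad w\text{ measurable with respect to }\cP.
\]
For $j=1$ we take $s=1$. This projection preserves $\cH_j$ and $\cL_{j-1}$.

Apply Lemma \ref{l:coord}(2) to $F_{j,k}\leq\Lambda_{j,k}$ and $\cP$. We obtain an action $\gamma$ of $\T^r$ on $Y_j$, and we put
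\[
V_{m,b,l}=\{\chi(mx)1_{B_b}(y')w(y):w\in W_l\}.
\]
By \eqref{e:index}, $\dim V_{m,b,l}\leq e_j$.

Call a triple $(m,b,l)$ \emph{relevant} if $l\neq0$, or if $j=1$ and $m\neq0$. For such triples $V_{m,b,l}\subset\cH_j$. We have
\[
\cH_j=L^2(\T\times Y')\otimes L^2_0(Y_j)\quad(j\geq2),\qquad\cH_1=L^2_0(\T\times Y_1),
\]
and $\cP$-measurable functions with zero mean are orthogonal to $W_0$. So for $f\in\cF$ the function $\bar f$ lies in the closed sum of the relevant spaces. Hence there is a finite set $\mathcal I$ of relevant triples such that $V=\bigoplus_{\mathcal I}V_{m,b,l}$ satisfies $\dist(f,V)<2\delta$ for all $f\in\cF$. Put $\mathcal I'=\{-K,\dots,K\}$ if $j\geq2$, and $\mathcal I'=\{0\}$ if $j=1$. For $f'\in\cF'$, the function $\bar f'$ is a linear combination of functions $\chi(mx)1_{B_b}(y')$ with $m\in\mathcal I'$.

Next we choose $N_1,\dots,N_s\in q\Z^r$ such that
\begin{equation}\label{e:freq}
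\text{the integers }m+l\cdot N_b,\ (m,b,l)\in\mathcal I,\text{ are pairwise distinct and lie outside }\mathcal I'.
\end{equation}
To see that this is possible, consider an equation $m+l\cdot N_b=\tilde m+\tilde l\cdot N_{\tilde b}$ between two different relevant triples. If $(b,l)=(\tilde b,\tilde l)$, it has no solution. Otherwise its linear part is non-zero, because $b\neq\tilde b$ forces $j\geq2$ and hence $l,\tilde l\neq0$. Likewise, an equation $m+l\cdot N_b=m'$ with $m'\in\mathcal I'$ has no solution if $l=0$, and has a non-zero linear part if $l\neq0$. So we only have to avoid finitely many affine hyperplanes, and these cannot cover the lattice $(q\Z^r)^s$.

Define
\[
h(x,y',y)=(x,y',\gamma^{-xN_b}y)\qquad\text{for }y'\in B_b.
\]
This map commutes with $\Lambda_{j,k}$. It commutes with $\phi^{1/q}$ because $N_b\in q\Z^r$. So $h\in\cG(q,k)$ by Lemma \ref{l:adm}. We have
\[
h^{-1}\phi^\b h(x,y',y)=(x+\b,y',\gamma^{\b N_b}y)\qquad\text{for }y'\in B_b.
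\]
Let $\b$ be any irrational number and $S=h^{-1}\phi^\b h$. Then $U_S$ acts on $V_{m,b,l}$ as the scalar $\chi(\b(m+l\cdot N_b))$. By \eqref{e:freq} these scalars are distinct for the triples in $\mathcal I$.

If $e_j<\infty$, choose $e_j$ vectors spanning each $V_{m,b,l}$, and let $w_i$ be the sum over $\mathcal I$ of the $i$-th vectors. Polynomial interpolation gives $Z_{U_S}(w_1,\dots,w_{e_j})=V$, which proves (a).

By \eqref{e:freq} there is also a Laurent polynomial $P$, bounded by $2$ on the unit circle, which equals $1$ at the eigenvalues of $U_S|_V$ and vanishes at $\chi(\b m)$ for $m\in\mathcal I'$. Indeed, one can approximate a continuous function with values in $[0,1]$ that has these properties, and correct the small errors by interpolation. Then $P(U_S)$ is the identity on $V$ and annihilates each $\bar f'$. Thus $\|P(U_S)f-f\|<6\delta$ and $\|P(U_S)f'\|<2\delta$, which proves (b).
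\end{proof}

\subsection{Weak limits of powers}

\begin{proposition}\label{p:O2}
Every set $\cO_2(a,\cF,\e)$ is accessible.
\end{proposition}

\begin{proof}
The operators $U_S^n-aI-(1-a)U_S$ have norm at most $2$. After a small change of $\cF$ and a decrease of $\e$, we may therefore assume that the functions in $\cF$ depend on $y_1$ only through a finite partition. By Lemma \ref{l:coord}(1) we can write $y_1=(y,u,v)$ with $u\in\T$ and $v\in[0,1]$, where $\Lambda_{1,k}$ acts only on $y$ and the functions in $\cF$ do not depend on $(u,v)$.

For $L\in\N$ consider the automorphism of $\T^2$ given by
\[
A(x,u)=\big((1+Lq)x+Lu,\ qx+u\big).
\]
It has determinant $1$ and fixes the point $(1/q,0)$. Let $h$ be the identity on $\{v<a\}$, and let it act by $A^{-1}$ on the coordinates $(x,u)$ on $\{v\geq a\}$. By Lemma \ref{l:adm}, $h\in\cG(q,k)$.

The map $\psi^t=h^{-1}\phi^th$ translates $(x,u)$ by $(t,0)$ if $v<a$, and by $((1+Lq)t,qt)$ if $v\geq a$. For $f,f'\in\cF$ put $c(t)=\langle f\circ\phi^t,f'\rangle$. This is a continuous function which does not depend on $L$, and
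\[
\langle U_{\psi^t}f,f'\rangle=a\,c(t)+(1-a)\,c\big((1+Lq)t\big).
\]
For $t_0=\a/(Lq)$ the right-hand side equals $a\,c(t_0)+(1-a)c(t_0+\a)$. As $L\to\infty$, this tends to $a\,c(0)+(1-a)c(\a)$. Since $\psi^\a=\phi^\a$, we can fix $L$ such that
\[
\big|\big\langle(U_{\psi^{t_0}}-aI-(1-a)U_{\psi^\a})f,f'\big\rangle\big|<\e/2\qquad\text{for all }f,f'\in\cF.
\]
If $\b$ is irrational and close enough to $\a$, then $\psi^\b$ is close to $\psi^\a$, and $n\b$ comes arbitrarily close to $t_0$ modulo $1$ for suitable $n\geq1$. Hence $\psi^\b\in\cO_2(a,\cF,\e)$.
\end{proof}

\subsection{Removing invariant vectors}
For $j\geq2$ the functions in $\cH_j$ have zero mean in the variable $y_j$. For $j=1$ this fails because of the circle coordinate, and we need one more conjugation.

\begin{lemma}\label{l:shear}
Let $\cF\subset\cH_1$ be finite and $\e>0$. There is $g\in\cG(q,k)$ which commutes with every $\phi^t$ and satisfies $\|\int f\circ g^{-1}\,dy_1\|_{L^2(\T)}<\e$ for all $f\in\cF$.
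\end{lemma}

\begin{proof}
Approximate each $f$ within $\e$ by a function $\bar f\in\cH_1$ that depends on $y_1$ only through a finite partition, the same for all $f$. Use the coordinates $y_1=(y,u,v)$ from Lemma \ref{l:coord}(1) and put $g(x,y,u,v)=(x+u,y,u,v)$. Then $g\in\cG(q,k)$ by Lemma \ref{l:adm}, and $g$ commutes with every $\phi^t$. Moreover
\[
\int\bar f\circ g^{-1}\,dy_1=\iint\bar f(x-u,y)\,du\,dy=\int\bar f\,d\mu=0.\qedhere
\]
\end{proof}

\section{Proof of the $(h,h+1)$-property}\label{s:hh}

Here $E=\{1\}$. Then $X=\T\times Y_1$, and $\cG(q,k)$ is the full centralizer of $\phi^{1/q}$. The towers below are modelled on those of \cite{Ku,BK2}.

\begin{proposition}\label{p:O3}
Every set $\cO_3(\mathcal A,\e)$ is accessible.
\end{proposition}

\begin{proof}
Let $\a=p/q$ be in lowest terms. After refining $\mathcal A$ we may assume that $\phi^{1/q}$ permutes its atoms. Let $\omega:X\to\mathcal A$ be the natural map. Choose a step function $\omega_0:[0,1/q)\to\mathcal A$ whose normalized distribution is that of $\omega$, and extend it equivariantly to $\T$. The extension has the same distribution as $\omega$.

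Split $Y_1$ into sets $Y^0,Y^1$ of measure $1/2$, and fix an integer $K>\max(3,2/\e)$. Each $x\in\T$ can be written uniquely as
\[
x=\frac bq+\frac{l+s}{qK},\qquad b\in\Z/q\Z,\quad l\in\{0,\dots,K-1\},\quad s\in[0,1).
\]
Put $\kappa(x,y)=(b-\iota lp+s)/q$ for $y\in Y^\iota$, $\iota\in\{0,1\}$. The map $\kappa:X\to\T$ preserves measure, and $\kappa\circ\phi^{1/q}=\kappa+1/q$. By Lemma \ref{l:iso} there is an automorphism $h$ commuting with $\phi^{1/q}$ such that $\omega_0\circ\kappa\circ h=\omega$. It suffices to construct towers for $\phi^\b$ and the partition defined by $\omega_0\circ\kappa$, and to pull them back by $h$.

Let $m$ be a large multiple of $q$, and put
\[
\b=\a+\frac1{qKm},\qquad I_n=n\b+\Big[0,\frac1{Km}\Big)=\frac{np}q+\Big[\frac n{qKm},\frac{n+q}{qKm}\Big).
\]
For $0\leq n\leq Km-q$ the interval $I_n$ lies in $np/q+[0,1/q)$. Two such intervals lie in the same sector only if their indices are congruent modulo $q$, so they are pairwise disjoint. Define
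\[
c_{i,\iota}=\bigcup_{l=0}^{K-2}I_{i+l(m+\iota)}\times Y^\iota,\qquad0\leq i<m+\iota.
\]
For $m\geq K+q$ these sets are disjoint, and each has measure $(K-1)/(2Km)$. So both towers have measure greater than $1/3$. The map $\phi^\b$ sends each level to the next one. The image of the top level differs from the base by at most two sets $I_n\times Y^\iota$. Therefore
\[
\sum_c\mu(\phi^\b c\,\triangle\,\tau c)\leq\frac2{Km}<\frac\e m.
\]

Now let $i\leq m-K-q$. Since $q$ divides $m$, a point of $I_{i+l(m+\iota)}$ has first digit $b=(i+\iota l)p$, second digit $l$, and $s\in[i/m,(i+K+q)/m)$. Hence
\[
\kappa(c_{i,0}\cup c_{i,1})\subset\frac{ip}q+\frac1q\Big[\frac im,\frac{i+K+q}m\Big).
\]
Each discontinuity of $\omega_0$ lies in this interval for at most $K+q$ values of $i$. So $\omega_0\circ\kappa$ is constant on $c_{i,0}\cup c_{i,1}$ for all but a number of indices $i$ that is bounded independently of $m$. The sets on which it is constant cover $X$ up to measure $1/K+O(1/m)$, which is less than $\e$ for large $m$. Thus $h^{-1}\phi^\b h\in\cO_3(\mathcal A,\e)$ for all large multiples $m$ of $q$, and $\b\to\a$ as $m\to\infty$.
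\end{proof}

\section{Proof of Theorems \ref{main} and \ref{smooth}}\label{s:proof}

\subsection{The induction}
For $e_j>1$, let $Q_{j,k}$ be the average of $\pi_j$ over $F_{j,k}$. It is the orthogonal projection onto the $F_{j,k}$-invariant vectors in $\cH_j$. Since $F_j$ is ergodic on $Y_j$,
\begin{equation}\label{e:mean}
\lim_{k\to\infty}Q_{j,k}f=\int f\,dy_j\qquad\text{for }f\in\cH_j.
\end{equation}
The limit is zero when $j\geq2$.

We construct rationals $\a_n=p_n/q_n$ in lowest terms, integers $k_n$, automorphisms $\mathfrak h_n\in\cG(q_n,k_n)$, diffeomorphisms $h_n\in\cD$ commuting with $\phi^{1/q_n}$, and open balls $\mathcal V_n$ in $(\cG,d_w)$. We write
\begin{gather*}
\fH_n=\mathfrak h_n\fH_{n-1},\qquad H_n=h_nH_{n-1},\qquad\Theta_n=H_n^{-1}\fH_n,\\
S_n=\fH_n^{-1}\phi^{\a_{n+1}}\fH_n,\qquad T_n=H_n^{-1}\phi^{\a_{n+1}}H_n=\Theta_nS_n\Theta_n^{-1}.
\end{gather*}
Fix $\eta>0$. Start with an arbitrary rational $\a_1$, with $k_1=1$, $\fH_0=H_0=\mathrm{id}$ and $\mathcal V_0=\cG$. At stage $n\geq1$ we have $S_{n-1}\in\mathcal V_{n-1}$, and we make the following choices in order.

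\begin{enumerate}
\item The test set $\fH_{n-1}\cO^{(n)}\fH_{n-1}^{-1}$ is accessible by Propositions \ref{p:O1}, \ref{p:O2} and \ref{p:O3}. So there is $h'\in\cG(q_n,k_n)$ such that $\a_n$ lies in the closure of the open set
\[
\mathcal B_n=\{\b:(h'\fH_{n-1})^{-1}\phi^\b(h'\fH_{n-1})\in\cO^{(n)}\}.
\]

\item If $e_1>1$, apply Lemma \ref{l:shear} with $q_n$, $k_n$ and $\e=1/n$ to the functions $f_{1,i}\circ(h'\fH_{n-1})^{-1}$, $i\leq n$, to obtain $g$. If $e_1=1$, let $g=\mathrm{id}$. Put $\mathfrak h_n=gh'$. Since $g$ commutes with the circle action, $\fH_n^{-1}\phi^\b\fH_n\in\cO^{(n)}$ for all $\b\in\mathcal B_n$.

\item By \eqref{e:mean} and the choice of $g$, there is $k_{n+1}>k_n$ such that
\begin{equation}\label{e:small}
\big\|Q_{j,k_{n+1}}(f_{j,i}\circ\fH_n^{-1})\big\|<\frac1n\qquad\text{for all }i,j\leq n\text{ with }j\in J,\ e_j>1.
\end{equation}

\item By Proposition \ref{p:dense}, choose $h_n\in\cD$ commuting with $\phi^{1/q_n}$ and so close to $\mathfrak h_n$ that $\Theta_n=H_{n-1}^{-1}h_n^{-1}\mathfrak h_n\fH_{n-1}$ satisfies $d_w(\Theta_n,\Theta_{n-1})<2^{-n}$.

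\item Both $\mathfrak h_n$ and $h_n$ commute with $\phi^{\a_n}$. Hence, as $\b\to\a_n$, we have $\fH_n^{-1}\phi^\b\fH_n\to S_{n-1}$ weakly and $H_n^{-1}\phi^\b H_n\to T_{n-1}$ in $\cD$. Choose a rational $\a_{n+1}\in\mathcal B_n$ so close to $\a_n$ that
\[
S_n\in\mathcal V_{n-1}\cap\cO^{(n)},\qquad d_\cD(T_n,T_{n-1})<2^{-n}\eta.
\]
Let $\mathcal V_n$ be a ball around $S_n$ of radius less than $2^{-n}$ whose closure lies in $\mathcal V_{n-1}\cap\cO^{(n)}$.
\end{enumerate}

By completeness, $S_n\to S$ in $\cG$, $\Theta_n\to\Theta$ in $\Aut(X,\mu)$ and $T_n\to T$ in $\cD$. We have $S\in\bigcap_n\cO^{(n)}$ and $d_\cD(T,\phi^{\a_1})<\eta$. Convergence in $\cD$ implies weak convergence, so
\begin{equation}\label{e:iso}
T=\Theta S\Theta^{-1}.
\end{equation}

\subsection{The symmetries of the limit}
Fix $j$ with $e_j>1$. For $\lambda\in\Lambda_{j,k_{n+1}}$ define an operator on $\cH_j$ by
\[
\tilde\pi_j(\lambda)=U_{\fH_n}\,\pi_j(\lambda)\,U_{\fH_n}^{-1}.
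\]
We have $U_{\fH_{n+1}}=U_{\fH_n}U_{\mathfrak h_{n+1}}$, and $U_{\mathfrak h_{n+1}}$ commutes with $\pi_j(\Lambda_{j,k_{n+1}})$ on $\cH_j$. So the definition does not change when $n$ is increased. Thus $\tilde\pi_j$ is a unitary representation of the whole group $\Lambda_j$. For all large $n$, the operator $\tilde\pi_j(\lambda)$ commutes on $\cH_j$ with $U_{S_n}=U_{\fH_n}U_{\phi^{\a_{n+1}}}U_{\fH_n}^{-1}$. Hence it commutes with $U_S|_{\cH_j}$.

Suppose that $w\in\cH_j$ is invariant under $\tilde\pi_j(F_j)$. Then $U_{\fH_n}^{-1}w$ is fixed by $Q_{j,k_{n+1}}$. For $n\geq\max(i,j)$, inequality \eqref{e:small} gives
\[
|\langle w,f_{j,i}\rangle|=\big|\big\langle U_{\fH_n}^{-1}w,\ Q_{j,k_{n+1}}(f_{j,i}\circ\fH_n^{-1})\big\rangle\big|\leq\frac{\|w\|}n.
\]
So $w$ is orthogonal to a dense subset of $\cH_j$, and $w=0$.

All hypotheses of Proposition \ref{p:crit} are now verified. Thus $S$ is weakly mixing and has properties 1--4. These properties are invariant under isomorphism, so by \eqref{e:iso} they hold for $T\in\cD$. This proves Theorem \ref{main} in the analytic setting and Theorem \ref{smooth} in the smooth setting. Since $\a_1$ and $\eta$ were arbitrary, $T$ can be taken arbitrarily close to any $\phi^\a$. \qed

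\end{document}
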